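\documentclass[11pt,onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1: }}{\hfill$\Box$\par\smallskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{On Garbling Layered Circuits with $O(\lambda/\log\log\lambda)$ Bits
per Gate from a Random Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies whether garbled circuits built from symmetric-key
cryptography must spend $\Omega(\lambda)$ bits per gate to achieve $\lambda$
bits of security. It is shown that for layered circuits they need not. In the
random oracle model, every layered Boolean circuit with $s$ gates can be
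garbled in polynomial time with $O(s\lambda/\log\log\lambda)$ bits. The scheme
is perfectly correct, hides both the input and the gate functions, and gives
advantage at most $T/2^\lambda$ to a computationally unbounded adversary making
$T$ queries. The main step is to garble an arbitrary secret gate of fan-in
$w\le\log\lambda/(2\log\log\lambda)$ with $O(\lambda)$ bits, compatibly with
free XOR. The best earlier bound for such a gate was $O(w\lambda)$.
\end{abstract}

\section{Introduction}

We study the size of garbled circuits. A garbling scheme~\cite{Yao,BHR} turns a
circuit into an encrypted form that can be evaluated on one encoded input,
revealing the output and nothing more. Suppose, for instance, that two parties
wish to compute on their private data in a constant number of rounds. One of
them garbles the circuit and sends it to the other, and for large circuits this
message accounts for nearly all of the communication. In Yao's construction
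each gate contributes a few ciphertexts of $\lambda$ bits, where $\lambda$ is
the security parameter.

Our setting is the one in which a random oracle is the only source of
cryptography. Here progress since Yao has been in the constant factor. XOR
gates can be made free~\cite{KS}, and the cost of an AND gate has been lowered
to $2\lambda$ bits~\cite{ZRE} and then to $1.5\lambda+5$ bits~\cite{RR}. The
constant $1.5$ is optimal for a single gate in broad classes of
schemes~\cite{JRR,XHX}. Larger savings are known for computations of a special
form, such as formulas~\cite{Kol}, conditional branches~\cite{HK20} and outer
products~\cite{HK21}.

Public-key assumptions allow much more. Couteau, Hazay, Hegde and
Kumar~\cite{CHHK} save a factor of $\sqrt{\log\lambda}$ by a black-box use of a
group, and algebraic assumptions give one bit per gate or
less~\cite{LWYY,ILL,MORS}. With a random oracle alone, a cost linear in the
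security parameter has been widely thought necessary (see~\cite{LS}). Li and
Song~\cite{LS} recently removed one part of this barrier. They separate the
adversary's number of queries $T$ from the statistical error $2^{-\kappa}$, and
garble a circuit of size $s$ and depth $D$ with
$O(s\log T+D\kappa^2\log T)$ bits. Against adversaries with
$T=2^{\Omega(\lambda)}$ queries, however, this bound is still linear in
$\lambda$ for every gate.

In this paper we ask whether a random oracle suffices for $o(\lambda)$ bits per
gate with full $\lambda$-bit security. We answer affirmatively for all layered
circuits, the class for which the circuit-size barrier in interactive secure
computation was broken in~\cite{BGI,Cou}. Every layered circuit with $s$ gates,
whatever its width, depth and wiring, has a private garbling of
\[
O\!\left(\frac{s\lambda}{\log\log\lambda}\right)
\]
bits, against which $T$ queries give advantage at most $T/2^\lambda$. For
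circuits that are not layered the question remains open.

The saving comes from a result that holds for any wiring. A gate with an
arbitrary secret truth table on $w\le\log\lambda/(2\log\log\lambda)$ inputs can
be garbled with $O(\lambda)$ bits, that is, within a constant factor of the
cost of one AND gate. The best earlier construction known to us, by Heath,
Kolesnikov and Ng~\cite{HKN}, uses $(2w-1)\lambda+2^w$ bits.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the model and
reviews the techniques that we build on. Section~\ref{sec:gates} shows how to
garble large gates, and Section~\ref{sec:security} proves that the scheme is
secure. Section~\ref{sec:layered} derives the bound for layered circuits and
discusses its scope, and Section~\ref{sec:conclusion} concludes. An algebraic
identity used in the construction is proved in the Appendix.

\section{Preliminaries}
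\label{sec:prelim}

Logarithms are to base 2. For $a,z\in\zo^w$, the inner product $\ip az$ is
taken modulo 2. The random oracle is a uniformly random function
$H:\zo^*\to\zo^\lambda$, and tuples are encoded injectively before they are
hashed. Randomized algorithms may draw uniform elements of a prime field. With
fair coins this takes expected polynomial time.

A circuit $C$ has $n\ge1$ input wires and a sequence of gates, some of which
are designated as outputs. Each gate reads earlier wires and defines a new one,
with which we identify it. A gate is either a two-input \emph{XOR gate} or a
\emph{lookup gate}, which has an arbitrary truth table. The \emph{topology}
$\Phi(C)$ is the description of $C$ with the truth tables of the lookup gates
erased. It is regarded as public. A circuit is \emph{layered} if all its gates
are lookup gates of fan-in two, and they are divided into layers $1,2,\ldots$
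so that a gate of layer $i$ reads only input wires and gates of layer $i-1$.

We use the simulation-based notion of privacy from~\cite{BHR}, with a concrete
bound.

\smallskip
\begin{definition}[Garbling Scheme]
A garbling scheme is a pair of polynomial-time oracle algorithms $(Gb,Ev)$. On
input $1^\lambda$ and $C$, the algorithm $Gb^H$ outputs a string $G$ and two
strings $E_i^0,E_i^1$ for every input wire $i$. The encoding of $x\in\zo^n$ is
$E(x)=(E_i^{x_i})_{i=1}^n$, and $Ev^H(\Phi(C),G,E(x))$ must always equal
$C(x)$. The \emph{size} of the garbling is the length of $G$.

The scheme has \emph{$\lambda$-bit privacy} if there is a polynomial-time
algorithm $Sim$ such that for all $C$ and $x$, and every computationally
unbounded $\A$ that makes at most $T$ oracle queries,
\[
\Big|\Pr\big[\A^H(G,E(x))=1\big]
-\Pr\big[\A^H\big(Sim^H(1^\lambda,\Phi(C),C(x))\big)=1\big]\Big|
\le T/2^\lambda .
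\]
\end{definition}
\smallskip

The simulator cannot program the oracle. Since the bound on the advantage is
fixed, a scheme cannot save space merely by running with a smaller security
parameter.

We next recall point-and-permute~\cite{BMR} and free XOR~\cite{KS}. The garbler
chooses a global secret $\Delta\in\zo^\lambda$ and assigns to each wire $v$ a
mask $\pi_v\in\zo$ and a string $W_v\in\zo^\lambda$. If $v$ carries the value
$x_v$, the evaluator holds the masked bit and the label
\begin{equation}
\hat x_v=x_v\oplus\pi_v,\qquad X_v=W_v\oplus\hat x_v\Delta .
\label{eq:inv}
\end{equation}
Consider a gate with $w$ inputs, whose masked bits form the vector $z$. By
adding labels, the evaluator obtains a label for each of the $2^w$ parities
$\ip az$ at no cost. The garbler can therefore offer two messages, of which the
evaluator reads the one chosen by a given parity. Such a message may be far
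shorter than $\lambda$, although its key is not. We will cut the garbled gate
into many short messages, each governed by its own parities. The following
definition isolates the information-theoretic problem that results.

\smallskip
\begin{definition}[Selector]
A \emph{$(w,\ell)$-selector} consists of a public list of pairs
$(a_j,a_j')\in\zo^w\times\zo^w$, for $1\le j\le J$, a randomized encoder and a
decoder. Given $g:\zo^w\to\zo$ and $L_0,L_1\in\zo^\ell$, the encoder outputs
\emph{entries} $M_j^{b,c}\in\zo^{w+2}$ for all $j$ and all $b,c\in\zo$. The
\emph{view} at $z\in\zo^w$ is
\[
M(z)=\Big(M_j^{\ip{a_j}z,\ip{a_j'}z}\Big)_{j=1}^J .
\]
We require that
\begin{enumerate}
\item given $z$ and $M(z)$, the decoder always outputs $g(z)$ and $L_{g(z)}$;
\item the distribution of $M(z)$ depends only on $z$, $g(z)$ and $L_{g(z)}$.
\end{enumerate}
The \emph{size} of the selector is the total length $4J(w+2)$ of its entries.
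\end{definition}
\smallskip

A selector is a kind of randomized encoding~\cite{IK}, and we need one of size
$O(\ell)$. It is known that long secrets can make arbitrary functions cheap, as
in amortized conditional disclosure of secrets~\cite{AA} and amortized
branching programs~\cite{Pot}. When the $w$ input bits are read one at a time,
those constructions cost a factor linear in $w$. They also amortize over a
length doubly exponential in $w$, and their function is public. Here the factor
must be constant, the length must not exceed $\lambda$, and $g$ must stay
hidden, since it depends on the masks.

\section{Garbling Large Gates}
\label{sec:gates}

The construction has three parts. We first express multiplication by the value
$h(z)$ of a public function through two rounds of sign changes, each sign being
a parity of $z$. We then use this identity to build a selector for a secret
function, and finally encrypt the entries of the selector.

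Throughout, $w\ge2$, $N=2^w$, $k=N/4$ and $\mu=w^2$. We fix a prime $p$ with
$2N<p<4N$, which exists by Bertrand's postulate, and write $\F=\F_p$. An
element of $\F$ can carry $w+1$ bits and can be written with $w+2$ bits.

\subsection{Multiplying by a Public Function}

Let $V_d$ be the space of polynomials of total degree at most $d$ in
$\F[y]=\F[y_1,\ldots,y_w]$. For $z\in\zo^w$, let $\sigma_z$ be the ring
automorphism of $\F[y]$ that sends $y_i$ to $(-1)^{z_i}y_i$. It is an
involution, and it acts on monomials by
\begin{equation}
\sigma_z(y^\nu)=(-1)^{\ip{\nu\bmod 2}{z}}\,y^\nu .
\label{eq:diag}
\end{equation}
Thus each coefficient of $\sigma_zP$ depends on $z$ through a single parity.

\smallskip
\begin{theorem}
\label{thm:identity}
There are a subspace $U\subseteq V_\mu$, a linear map $\Pi:\F[y]\to U$, and a
polynomial $Q_h\in V_{3w}$ for every $h:\zo^w\to\F$, such that
\begin{equation}
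\Pi\,\sigma_z\big(Q_h\cdot\sigma_zP\big)=h(z)\,P
\qquad\text{for all }P\in U\text{ and }z\in\zo^w .
\label{eq:identity}
\end{equation}
The dimension $u$ of $U$ satisfies
\begin{equation}
\dim V_\mu\le2u,\qquad \dim V_{\mu+3w}\le41u,\qquad u\le(e(w+1))^w .
\label{eq:dims}
\end{equation}
A basis of $U$, the restriction of $\Pi$ to $V_{\mu+3w}$ and the map
$h\mapsto Q_h$ are computable deterministically in time $w^{O(w)}$.
\end{theorem}
\smallskip

The proof is in the Appendix. The idea is to choose $Q_h$ equal to $h(z)$, to
high order, at the point $((-1)^{z_1},\ldots,(-1)^{z_w})$. Conjugation by
$\sigma_z$ moves that point to $(1,\ldots,1)$. There, multiplication acts as
the scalar $h(z)$ on a window of $w$ consecutive orders of the Taylor
expansion. In $w$ variables, the window ending at order $w^2$ holds a constant
fraction of all the coefficients involved.

\subsection{Hiding the Function}

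Whoever applies~(\ref{eq:identity}) must know $h$. As in~\cite{HKN}, we reveal
a random table only on the half of the cube that contains $z$. We do so for
every parity, and we let the tables form a packed secret sharing~\cite{FY} of
$g$. Each table is then applied to only an $O(1/N)$ fraction of the label, so
that the total cost is independent of the number of tables.

\smallskip
\begin{theorem}
\label{thm:selector}
For all $w\ge2$ and $\ell\ge0$ there is a $(w,\ell)$-selector of size at most
$923\,\ell+\Gamma(w)$, where $\Gamma(w)=2^{w\log w+O(w)}$. Its encoder and
decoder run in time polynomial in $\ell$ and $w^w$.
\end{theorem}
\smallskip

\begin{pf}
Fix $N+k$ distinct elements of $\F$, denoted $\alpha_a$ for $a\in\zo^w$ and
$\beta_i$ for $1\le i\le k$. Lagrange interpolation gives constants
$\gamma_{i,a}$ such that
\begin{equation}
R(\beta_i)=\sum_a\gamma_{i,a}R(\alpha_a)
\label{eq:lagrange}
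\end{equation}
for every univariate polynomial $R$ of degree less than $N$. This also holds
when the coefficients of $R$ lie in a vector space over $\F$.

\emph{Encoding.} Independently for each $z'\in\zo^w$, choose
$r_{z'}\in\F[t]$ uniformly among the polynomials of degree less than $N/2+k$
that satisfy
\[
r_{z'}(\beta_1)=\cdots=r_{z'}(\beta_k)=g(z').
\]
For $a\in\zo^w$ and $b\in\zo$, define the table
\[
h_{a,b}(z')=
\begin{cases}
r_{z'}(\alpha_a)&\text{if }\ip a{z'}=b,\\
0&\text{otherwise,}
\end{cases}
\]
and write $Q_{a,b}$ for the polynomial $Q_{h_{a,b}}$ of
Theorem~\ref{thm:identity}.

Cut $L_0$ and $L_1$ into blocks of $ku(w+1)$ bits, padding the last block with
zeros. By a fixed injection, regard each block as an element of $U^k$. All
blocks use the same tables and are otherwise treated independently, so we
describe one of them. Let $(\Lambda_{b,1},\ldots,\Lambda_{b,k})\in U^k$ be the
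block of $L_b$. Let $S(t)$ be the polynomial of degree less than $k$, with
coefficients in $U$, such that $S(\beta_i)=\Lambda_{1,i}-\Lambda_{0,i}$ for all
$i$. For each $a$, choose independent uniform masks $\rho_a\in V_\mu$ and
$\rho_a'\in V_{\mu+3w}$.

The view at $z$ is to consist of the tables $h_{a,\ip az}$ for all $a$,
followed, for each block, by
\begin{align}
A_a&=\sigma_zS(\alpha_a)+\rho_a\ \in V_\mu
   &&(a\in\zo^w),\label{eq:A}\\
B_a&=\rho_a'-\sigma_z\big(Q_{a,\ip az}\,\rho_a\big)\ \in V_{\mu+3w}
   &&(a\in\zo^w),\label{eq:B}\\
D_i&=\Lambda_{0,i}-\sum_a\gamma_{i,a}\,\Pi\rho_a'\ \in U
   &&(1\le i\le k).\label{eq:D}
\end{align}
We write $A_a$ and $B_a$ in the monomial basis and $D_i$ in a basis of $U$, and
assign one index $j$ to each field element of the view.

Each of these elements depends on $z$ through at most two fixed parities. A
value of $h_{a,\ip az}$ depends on $\ip az$. By~(\ref{eq:diag}), the
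coefficient of $y^\nu$ in $A_a$ depends on $\ip{\nu\bmod2}z$. The vectors $D_i$
do not depend on $z$. In these three cases we complete the pair $(a_j,a_j')$
with zero vectors and let the entries ignore the unused superscripts. For the
coefficient of $y^\nu$ in $B_a$, the pair is $(a,\nu\bmod2)$, and $M_j^{b,c}$
is the coefficient of $y^\nu$ in $\rho_a'-(-1)^cQ_{a,b}\,\rho_a$. The encoder
can therefore compute all entries without knowing $z$.

\emph{Decoding.} The tables contain $h_{a,\ip az}(z)=r_z(\alpha_a)$ for every
$a$, so~(\ref{eq:lagrange}) yields $r_z(\beta_1)=g(z)$. They also determine
$Q_{a,\ip az}$. For each block, the decoder computes
\[
Y_a=\Pi\Big(\sigma_z\big(Q_{a,\ip az}\,A_a\big)+B_a\Big).
\]
The terms in $\rho_a$ cancel, and~(\ref{eq:identity}) gives
$Y_a=r_z(\alpha_a)S(\alpha_a)+\Pi\rho_a'$. The product $r_z(t)S(t)$ has degree
at most $N/2+2k-2<N$. Hence, by~(\ref{eq:lagrange}),
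\begin{equation}
D_i+\sum_a\gamma_{i,a}Y_a=\Lambda_{0,i}+r_z(\beta_i)S(\beta_i)
=\Lambda_{g(z),i}.
\label{eq:decode}
\end{equation}
This recovers $L_{g(z)}$.

\emph{Privacy.} Fix $z$ and consider the tables first. For $z'\ne z$, they
contain $r_{z'}(\alpha_a)$ precisely for those $a$ with $\ip a{z\oplus z'}=0$,
and there are exactly $N/2$ such $a$. A polynomial of degree less than $N/2+k$
can be prescribed freely and uniquely at these $N/2$ points and at
$\beta_1,\ldots,\beta_k$. The revealed values are thus uniform, whatever
$g(z')$ may be. The distribution of $r_z$ depends only on $g(z)$, and the
polynomials for different points are independent. So the joint distribution of
the tables in the view depends only on $z$ and $g(z)$.

Now condition on all the polynomials $r_{z'}$. By~(\ref{eq:A})
and~(\ref{eq:B}), the map $(\rho_a,\rho_a')\mapsto(A_a,B_a)$ is a bijection of
$V_\mu\times V_{\mu+3w}$. The pairs $(A_a,B_a)$, over all $a$ and all blocks,
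are therefore jointly uniform and independent of the tables. Finally, $Y_a$ is
a function of $z$, the tables and $(A_a,B_a)$. By~(\ref{eq:decode}), each $D_i$
is determined by these data together with $L_{g(z)}$. This proves the second
requirement.

\emph{Size.} The tables take $N^2$ indices. By~(\ref{eq:dims}) and $N=4k$, a
block takes at most $2Nu+41Nu+ku=173ku$ indices. There are at most
$1+\ell/(ku(w+1))$ blocks, so
\[
4J(w+2)\le692\,\frac{w+2}{w+1}\,\ell+4(w+2)(N^2+173ku).
\]
The first term is at most $923\,\ell$ because $w\ge2$. The second is at most
$2^{w\log w+O(w)}$ by~(\ref{eq:dims}). For each block, all computations are
linear algebra in dimension $w^{O(w)}$.
\end{pf}

\subsection{The Garbling Scheme}
\label{ssec:scheme}

From now on $\lambda$ is sufficiently large and
\begin{equation}
w=\left\lfloor\frac{\log\lambda}{2\log\log\lambda}\right\rfloor .
\label{eq:w}
\end{equation}
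Then $w\log w\le\frac12\log\lambda$ and $w=o(\log\lambda)$, so
$\Gamma(w)\le\lambda^{2/3}$.

Let $C$ be a circuit whose lookup gates have fan-in at most $w$. By adding
dummy inputs we take the fan-in to be exactly $w$. The same wire may occur
several times among the inputs of a gate. A lookup gate is \emph{inner} if some
gate reads it, and \emph{final} otherwise. The algorithm $Gb$ proceeds as
follows.
\begin{enumerate}
\item Choose $\Delta\in\zo^\lambda$ uniformly. For every input wire and lookup
gate $v$, choose $(\pi_v,W_v)$ uniformly and independently. For an XOR gate,
let $(\pi_v,W_v)$ be the XOR of the pairs of its two inputs.
\item For a lookup gate $v$ with inputs $v_1,\ldots,v_w$ and truth table $f_v$,
put
\[
g_v(z)=f_v(z_1\oplus\pi_{v_1},\ldots,z_w\oplus\pi_{v_w})\oplus\pi_v .
\]
Run the encoder of Theorem~\ref{thm:selector} on $g_v$ with fresh randomness.
If $v$ is inner, use $\ell=\lambda$ and $L_b=W_v\oplus b\Delta$. If $v$ is
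final, use $\ell=0$.
\item Write $W_v[a]=\bigoplus_{i:\,a_i=1}W_{v_i}$ for $a\in\zo^w$. Encrypt each
entry of gate $v$ as
\begin{equation}
M_j^{b,c}\oplus
H\big(v,j,b,c,\;W_v[a_j]\oplus b\Delta,\;W_v[a_j']\oplus c\Delta\big),
\label{eq:row}
\end{equation}
with the oracle output truncated to $w+2$ bits.
\item Let $G$ consist of all ciphertexts~(\ref{eq:row}) and the masks $\pi_v$
of the outputs. For each input wire $i$, let
$E_i^b=(b\oplus\pi_i,\;W_i\oplus(b\oplus\pi_i)\Delta)$.
\end{enumerate}

The algorithm $Ev$ computes the pairs~(\ref{eq:inv}) in order, omitting $X_v$
for final gates. For input wires they are given by $E(x)$, and for XOR gates
they are obtained by addition. At a lookup gate $v$, put
$z=(\hat x_{v_1},\ldots,\hat x_{v_w})$ and
\begin{equation}
X_v[a]=\bigoplus_{i:\,a_i=1}X_{v_i}=W_v[a]\oplus\ip az\Delta .
\label{eq:parity}
\end{equation}
Call a ciphertext~(\ref{eq:row}) \emph{active} if
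$(b,c)=(\ip{a_j}z,\ip{a_j'}z)$, and \emph{inactive} otherwise.
By~(\ref{eq:parity}), the pad of an active ciphertext comes from the query
$(v,j,b,c,X_v[a_j],X_v[a_j'])$, which the evaluator can make. It thus obtains
the view $M(z)$. Decoding gives $g_v(z)=\hat x_v$ and, for an inner gate,
$L_{g_v(z)}=X_v$. Each output is recovered as $\hat x_v\oplus\pi_v$, so the
scheme is perfectly correct.

\section{Security of the Garbling Scheme}
\label{sec:security}

We now prove that the scheme is private. The argument is the usual one for free
XOR in the random oracle model. The active ciphertexts can be simulated
exactly, and the pad of an inactive ciphertext cannot be queried without
guessing $\Delta$.

\smallskip
\begin{theorem}
\label{thm:lookup}
The scheme of Section~\ref{ssec:scheme} is a garbling scheme with $\lambda$-bit
privacy for circuits made of XOR gates and lookup gates of fan-in at most
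$\log\lambda/(2\log\log\lambda)$. For a circuit with $s_1$ inner gates, $s_0$
final gates and $m$ outputs, the garbling has size at most
\[
923\,\lambda s_1+\lambda^{2/3}(s_0+s_1)+m .
\]
Each input bit is encoded by $\lambda+1$ bits.
\end{theorem}
\smallskip

\begin{pf}
Correctness was shown above. The size and the running time follow from
Theorem~\ref{thm:selector} and~(\ref{eq:w}). It remains to prove privacy.

The simulator chooses $(\hat x_v,X_v)$ uniformly and independently for all
input wires and lookup gates, and extends these pairs to XOR gates by addition.
The pairs of the input wires form the encoded input. At a lookup gate $v$ with
masked input $z$, it runs the selector on the constant function $\hat x_v$,
with $L_0=L_1=X_v$ if $v$ is inner and with $\ell=0$ otherwise. It encrypts the
view $M(z)$ with the pads that the evaluator would use, and chooses the
inactive ciphertexts uniformly. For each output $v$ it sets
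$\pi_v=\hat x_v\oplus x_v$, reading $x_v$ from $C(x)$.

Fix $C$ and $x$. Define a hybrid experiment that differs from the real one only
in that the pads of inactive ciphertexts are fresh uniform strings, independent
of $H$.

We claim that in the hybrid, conditioned on any value of $\Delta$, the tuple
\[
\big(H,\;G,\;E(x),\;(\hat x_v,X_v)_v\big)
\]
has the same distribution as in the simulation. For fixed $\Delta$,
equation~(\ref{eq:inv}) is a bijection between $(\pi_v,W_v)$ and
$(\hat x_v,X_v)$. So the latter pairs are uniform and independent on input
wires and lookup gates, and they add at XOR gates. Condition on them as well.
The inputs of all the selectors are now fixed, and their random choices are
independent of each other and of $H$. At gate $v$ we have $g_v(z)=\hat x_v$
and, if $v$ is inner, $L_{g_v(z)}=X_v$. By the second requirement on a
selector, $M(z)$ is distributed as in the simulation. The active pads agree
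by~(\ref{eq:parity}), the inactive ciphertexts are uniform and independent, and
the output masks agree by~(\ref{eq:inv}). This proves the claim. In particular,
the tuple is independent of $\Delta$.

We next compare the hybrid with the real experiment. The oracle arguments
in~(\ref{eq:row}) do not depend on $H$, and they are distinct because their
prefixes $(v,j,b,c)$ are distinct. Starting from the hybrid, let $H'$ be $H$
with the first $w+2$ output bits at each inactive argument replaced by the
corresponding fresh pad. Then $(H',G,E(x))$ is distributed as in the real
experiment. The executions of $\A$ with $H$ and with $H'$ coincide until $\A$
queries an inactive argument. Its advantage is therefore at most the
probability that it makes such a query in the hybrid.

By~(\ref{eq:parity}), the argument with prefix $(v,j,b,c)$ ends in
\[
X_v[a_j]\oplus\big(b\oplus\ip{a_j}z\big)\Delta,\qquad
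X_v[a_j']\oplus\big(c\oplus\ip{a_j'}z\big)\Delta .
\]
If it is inactive, at least one of the two coefficients of $\Delta$ equals 1.
Fix the tuple above and the coins of $\A$. This fixes its queries and leaves
$\Delta$ uniform. Each query has only one prefix, so it is an inactive argument
for at most one value of $\Delta$. The probability in question is at most
$T/2^\lambda$.
\end{pf}

\section{Layered Circuits}
\label{sec:layered}

We now cut a layered circuit at regularly spaced layers, as is done
in~\cite{BGI,Cou}. This divides the number of gates by $d$ and raises their
fan-in to $2^d$. It would be a loss if the cost of a gate were proportional to
its fan-in. With Theorem~\ref{thm:lookup} it gives our main result.

\smallskip
\begin{theorem}
\label{thm:main}
In the random oracle model there is a garbling scheme with $\lambda$-bit
privacy for layered circuits, in which a circuit with $s$ gates has a garbling
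of size $O(s\lambda/\log\log\lambda)$ and each input bit is encoded by
$\lambda+1$ bits. The implied constant is absolute.
\end{theorem}
\smallskip

\begin{pf}
Let $w$ be as in~(\ref{eq:w}), and put
$d=\lfloor\log w\rfloor=(1-o(1))\log\log\lambda$. Fix a layering of the
topology. For some residue $r$ modulo $d$, the layers $i\equiv r\pmod d$
contain at most $s/d$ gates in total. Call these the \emph{cut gates}.

Let $v$ be a cut gate or an output, lying in layer $i$. Let $i'$ be the largest
integer below $i$ with $i'\equiv r\pmod d$. Expand $v$ into the two wires it
reads, and continue until reaching input wires or gates of layer $i'$. If
$i'\le0$, only input wires are reached. The result is a binary tree of depth at
most $d$. Hence $v$ is a function of at most $2^d\le w$ input wires and cut
gates, and its truth table is computable in time polynomial in $\lambda$.

Replace each such $v$ by the corresponding lookup gate and discard all other
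gates, using input wires as dummy inputs where needed. The new circuit computes
the same function as $C$. Its topology depends only on $\Phi(C)$, so the
simulator of Theorem~\ref{thm:lookup} applies. It has at most $s$ gates and at
most $s$ outputs, and only cut gates can be inner. The size of its garbling is
therefore at most
\[
\frac{923\,\lambda s}{d}+\lambda^{2/3}s+s
=O\!\left(\frac{s\lambda}{\log\log\lambda}\right).
\]
\end{pf}

We add four remarks on the scope of the theorem.
\begin{itemize}
\item[(a)] The bound has no additive term in the depth or in the number of
outputs, and it requires no minimum width. It holds for a single garbling of a
single circuit. It does not conflict with the lower bounds of~\cite{JRR,XHX},
which concern one gate in isolation. Our scheme also spends $\Omega(\lambda)$
bits on each label that it produces, but most wires of the original circuit
receive no label.

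\item[(b)] Local wiring gives a larger saving. Suppose that the inputs form
layer 0, and that the gate at position $j$ of layer $i$ reads only positions
among $j-1,j,j+1$ of layer $i-1$. A gate then depends on at most $2d+1$ wires
lying $d$ layers below it. Taking $d=\lfloor(w-1)/2\rfloor$ in the same proof
gives $O(\lambda\log\log\lambda/\log\lambda)$ bits per gate.

\item[(c)] The result is asymptotic. With the constants above, the scheme is
far larger than that of~\cite{RR} at any practical value of $\lambda$. It does
show that no lower bound of the form $\Omega(s\lambda)$ holds for layered
circuits in the random oracle model.

\item[(d)] Layering is used only to find $o(s)$ cut gates such that each cut
gate and each output is a function of at most $w$ earlier cut gates and input
wires. Any circuit given with such a set has a garbling of size $o(s\lambda)$.
The averaging argument fails when most gates feed much later layers, and we do
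not obtain $o(\lambda)$ bits per gate for general circuits.
\end{itemize}

\section{Conclusion}
\label{sec:conclusion}

We have shown that a random oracle suffices to garble layered circuits with
$O(\lambda/\log\log\lambda)$ bits per gate and full $\lambda$-bit privacy. The
construction uses the labels that free XOR provides for all parities of the
inputs of a gate. Together with polynomial interpolation to high order and
packed secret sharing, they allow a secret gate of nearly logarithmic fan-in to
be garbled with $O(\lambda)$ bits. It remains open whether $o(\lambda)$ bits
per gate suffice for all circuits, and whether the method can yield savings at
practical parameters.

\appendix[Proof of Theorem~\ref{thm:identity}]

For $z\in\zo^w$, let $\m_z$ be the ideal of $\F[y]$ generated by the
polynomials $y_i-(-1)^{z_i}$, and write $\m$ for the ideal with $z=0$. Since
$p$ is odd, these are $2^w$ distinct maximal ideals. Note that
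$\sigma_z(\m_z)=\m$.

The proof rests on the fact that each additional order of flatness on the cube
costs only two degrees. This fact is not new. Ball, Podolskii and
Prior~\cite[Lemma~7]{BPP} use such flat extensions, together with masked
sign-flipped messages similar to~(\ref{eq:A}), to construct private
simultaneous messages protocols. The reduction in the proof below is the one
behind the Nullstellensatz with multiplicities~\cite{BS}. Comparing spaces of
polynomials of nearby degrees is likewise a familiar device, for example in
interference alignment~\cite{CJ}.

\smallskip
\begin{lemma}
\label{lem:flat}
For every $h:\zo^w\to\F$ and $K\ge1$ there is a polynomial $Q$ of degree at
most $w+2(K-1)$ such that $Q-h(z)\in\m_z^K$ for all $z\in\zo^w$.
\end{lemma}
\smallskip

We derive the theorem first and then prove the lemma.
\smallskip

\begin{pf}[Proof of Theorem~\ref{thm:identity}]
Let $Q_h\in V_{3w}$ satisfy $Q_h-h(z)\in\m_z^w$ for all $z$. Such a polynomial
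exists by Lemma~\ref{lem:flat} with $K=w$. The conditions form a linear system
with $w^{O(w)}$ equations and unknowns, and we take the solution found by a
fixed elimination procedure.

The polynomials $(y-1)^\nu=\prod_i(y_i-1)^{\nu_i}$ form a basis of $\F[y]$.
With $|\nu|=\sum_i\nu_i$, those with $|\nu|\le d$ span $V_d$, and those with
$|\nu|\ge d$ span $\m^d$. Put
\[
U=\operatorname{span}\big\{(y-1)^\nu:\ \mu-w<|\nu|\le\mu\big\},
\]
and let $\Pi$ fix these basis elements and send all the others to zero. Then
$U\subseteq V_\mu\cap\m^{\mu-w+1}$, and $\Pi$ vanishes on $\m^{\mu+1}$. On
$V_{\mu+3w}$, the map $\Pi$ is computed by a change of basis in dimension
$w^{O(w)}$.

Let $P\in U$. Since $\sigma_z$ is a ring automorphism and an involution,
\[
\sigma_z(Q_h\cdot\sigma_zP)=(\sigma_zQ_h)\,P
=h(z)P+\sigma_z\big(Q_h-h(z)\big)\,P .
\]
The last term lies in $\m^w\cdot\m^{\mu-w+1}=\m^{\mu+1}$. Applying $\Pi$
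gives~(\ref{eq:identity}).

For the dimensions, recall that $\dim V_d=\binom{d+w}{w}$ and $\mu=w^2$. First,
\[
\frac{\dim V_{\mu-w}}{\dim V_\mu}
=\prod_{i=1}^w\Big(1-\frac{w}{\mu+i}\Big)
\le\Big(1-\frac1{w+1}\Big)^w\le\frac12 ,
\]
so $u=\dim V_\mu-\dim V_{\mu-w}\ge\frac12\dim V_\mu$. Second,
\[
\frac{\dim V_{\mu+3w}}{\dim V_\mu}
=\prod_{i=1}^w\Big(1+\frac{3w}{\mu+i}\Big)
\le\Big(1+\frac3w\Big)^w\le e^3 ,
\]
so $\dim V_{\mu+3w}\le2e^3u\le41u$. Finally,
$u\le\binom{w^2+w}{w}\le(e(w+1))^w$.
\end{pf}

\begin{pf}[Proof of Lemma~\ref{lem:flat}]
The ideals $\m_z^K$ are pairwise comaximal. By the Chinese remainder theorem,
some polynomial $Q^*$ satisfies $Q^*-h(z)\in\m_z^K$ for all $z$. In one
variable $y_i$, the polynomials $y_i^{\epsilon}(y_i^2-1)^j$ with
$\epsilon\in\zo$ and $j\ge0$ include exactly one of each degree, so they form a
basis. Consequently we can write
\[
Q^*=\sum_\nu q_\nu(y)\prod_{i=1}^w(y_i^2-1)^{\nu_i}
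\]
with every $q_\nu$ multilinear. Each $y_i^2-1$ lies in every $\m_z$, so the
terms with $|\nu|\ge K$ lie in every $\m_z^K$. Deleting them preserves the
congruences and leaves a polynomial of degree at most $w+2(K-1)$.
\end{pf}

\end{document}
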